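\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{dem}{\noindent\textit{Proof:} }{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\newcommand{\Si}{\mathfrak S}
\newcommand{\ii}{\boldsymbol i}
\newcommand{\w}{\mathsf w}
\newcommand{\R}{\mathsf R}
\newcommand{\Ro}{\mathring{\mathsf R}}
\newcommand{\U}{\mathsf U}
\newcommand{\Hh}{\mathsf H}
\newcommand{\X}{\mathsf X}
\newcommand{\Sp}{\mathsf S}
\newcommand{\Char}{\mathrm{Char}_p}
\newcommand{\Dec}{\mathrm{Dec}_p}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\PS}{\mathrm{PSPACE}}
\newcommand{\CP}{\mathrm{C_{=}P}}

\begin{document}
\title{PSPACE-completeness for the simple characters of the symmetric groups}
\author{Claude}
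\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the symmetric group $\Si_n$ over a field of fixed characteristic $p\ge5$. Using a KLR-like presentation, we show that computing the formal characters of its simple modules is $\PS$-complete. It follows that the decomposition numbers of $\Si_n$ are not given by any counting formula, with or without signs, unless $\PS=\mathrm{PP}$. The same is true of the weight multiplicities of the simple $GL_n$-modules.
\end{abstract}

\section{Introduction}
The subject of this article is the modular representation theory of the symmetric group $\Si_n$. Its main open problem is to find the characters of the simple modules $D^\mu$, or equivalently the decomposition numbers $[S^\lambda:D^\mu]$. See \cite{HT} for recent progress.

\medskip
For the Iwahori-Hecke algebra in characteristic zero the corresponding problem is solved. By Ariki's Theorem \cite{Ar}, the decomposition numbers are values of Kazhdan-Lusztig polynomials, and these have signed counting formulas \cite{Br}. In characteristic $p$, much of the hope has rested on the KLR presentation of Brundan, Kleshchev and Rouquier \cite{BK,Ro}. Such presentations are now known for many algebras that generalize $\Bbbk\Si_n$, among them the bt-algebra, by Ryom-Hansen's work \cite{RH}. The question that we take up is how explicit an answer they can possibly lead to.

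\medskip
Two earlier results frame this question. Riche and Williamson \cite{RW} expressed the decomposition numbers in terms of $p$-Kazhdan-Lusztig polynomials, which are themselves computed from ranks of intersection forms. Williamson \cite{Wi} showed that certain $1\times1$ intersection forms are given by words in divided difference operators and can be exponentially large. This disproved James' conjecture, see also \cite{Sp}. Neither result excludes a combinatorial rule, or even a fast algorithm, for a fixed prime.

\medskip
Our main Theorem \ref{main} excludes both, for every fixed prime $p\ge5$, under standard assumptions from complexity theory. In part {\bf b)} we show that computing the coefficients $\dim e(\ii)D^\lambda$ of the formal characters is $\PS$-complete, even with partitions written in unary. So there is a polynomial time algorithm for them if and only if $\mathrm P=\PS$. In part {\bf c)} we deduce that the decomposition numbers are not in $\#\mathrm P$, nor differences of $\#\mathrm P$ functions, unless $\PS=\mathrm{PP}$.

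\medskip
The use of complexity classes to rule out combinatorial rules is due to Pak and his collaborators. For example, Ikenmeyer, Pak and Panova \cite{IPP} showed that the squares of the ordinary characters of $\Si_n$ are not in $\#\mathrm P$ unless the polynomial hierarchy collapses. However, ordinary characters, Kostka numbers and Kronecker coefficients all have formulas \emph{with} signs. Our result says that the modular problem lies beyond such formulas as well. We are not aware of an earlier statement of this kind.

\medskip
The proof rests on the following universality property, see Propositions \ref{universal} and \ref{transfer}. For any symmetric $2\times2$ matrices $M_{r,j}$ over $\mathbb F_p$, we construct in polynomial time $\lambda$, $\ii$ and a positive integer $c$ such that
\begin{equation}\label{key}
\dim e(\ii)D^\lambda=c\cdot\rank\sum_{r=1}^R M_{r,1}\otimes M_{r,2}\otimes\cdots\otimes M_{r,N}.
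\end{equation}
The idea of letting divided differences compute inside an intersection form is Williamson's. Two new ingredients are needed. First, $p$ is fixed, and so the construction must take place in bounded rank. We use Webster's tensor product algebras \cite{We} for $\mathfrak{sl}_4$. Second, the form must have exponential size and prescribed entries. This is achieved by the special unit of Lemma \ref{special}, together with the Frobenius identity.

\medskip
The paper is laid out as follows. Section \ref{notation} contains the notation. In section \ref{algebraT} we recall Webster's algebra $T$ and describe weight spaces of its simple modules as ranks of Gram matrices. In section \ref{units} we calculate these matrices for two kinds of building blocks, and in section \ref{kronecker} we assemble the blocks to obtain the matrix in \eqref{key}. Section \ref{passage} passes from $T$ to $\Si_n$. The final section \ref{final} contains the statement and proof of the main Theorem.

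\section{Partitions, characters and counting classes}\label{notation}
This section collects the notation for symmetric groups and for complexity classes.

\medskip
Fix a prime $p\ge5$ and set $\Bbbk=\overline{\mathbb F}_p$. For a partition $\lambda$ of $n$, with conjugate $\lambda'$, let $S^\lambda$ be the Specht module for $\Bbbk\Si_n$. If $\lambda$ is $p$-regular, let $D^\lambda$ be its simple head. The numbers $d_{\lambda\mu}=[S^\lambda:D^\mu]$ satisfy $d_{\mu\mu}=1$, and they vanish unless $\mu\unrhd\lambda$.

For $\ii\in\mathbb F_p^n$, let $e(\ii)$ be the projector onto the simultaneous generalized $\ii$-eigenspace of the Jucys-Murphy elements $L_1,\ldots,L_n$. The numbers $\dim e(\ii)M$ make up the \emph{formal character} of a module $M$. The formal characters of the $D^\mu$ are linearly independent, and $\dim e(\ii)S^\lambda$ is the number of standard $\lambda$-tableaux with residue sequence $\ii$, see \cite{Kl}. We study the functions
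\[
\Char(\lambda,\ii)=\dim e(\ii)D^\lambda,\qquad \Dec(\lambda,\mu)=d_{\lambda\mu}.
\]
Inputs are written in unary, so that `polynomial' means polynomial in $n$.

\medskip
A function is in $\#\mathrm P$ if it counts objects of polynomial size that can be recognized in polynomial time. The differences of such functions form the class $\mathrm{GapP}$, which is our meaning of a `counting formula with signs'. This class contains the functions computable in polynomial time, and it is closed under uniform sums of exponentially many terms and uniform products of polynomially many factors \cite{FFK}. The same holds relative to any oracle. The zero sets of $\mathrm{GapP}$ functions form the class $\CP$. We have
\[
\CP\subseteq\mathrm{PP}\subseteq\mathrm{CH}\subseteq\PS,
\]
where $\mathrm{CH}=\mathrm{PP}\cup\mathrm{PP}^{\mathrm{PP}}\cup\cdots$ is the counting hierarchy. It is widely believed that $\mathrm{CH}\ne\PS$.

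\medskip
We write $e_k,h_k,s_\nu$ for the elementary, complete and Schur symmetric polynomials.

\section{The algebra $T$}\label{algebraT}
Here we recall the tensor product algebra for $\mathfrak{sl}_4$ and derive a formula for weight spaces of its simple modules.

\medskip
A \emph{word} is a sequence of \emph{reds} $\R_1,\R_2,\R_3$ and \emph{letters} $1,2,3$. We say that $\R_j$ and $j$ have \emph{colour} $j$. Fix a sequence of reds and consider the words $\w$ having this sequence of reds. Let $\mathrm{Pol}_\w$ be the polynomial ring over $\Bbbk$ with one variable for each letter of $\w$. Let $\tilde T$ be the algebra of operators on $\bigoplus_\w\mathrm{Pol}_\w$ generated by the projections $1_\w$, the variables (of degree $2$), and the following \emph{crossings} of two neighbouring symbols.
\begin{itemize}
\item The crossing $jj\to jj$ is the divided difference $\partial f=(f-sf)/(x-x')$, where $x,x'$ are the left and right variables and $s$ exchanges them. It has degree $-2$.
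\item In all other crossings the variables travel with their letters. The crossing $j\,(j+1)\to(j+1)\,j$ multiplies by the variable of $j+1$ minus the variable of $j$. The crossing $j\,\R_j\to\R_j\,j$ multiplies by the variable of $j$. These two crossings and their reverses have degree $1$.
\item The reverses just mentioned multiply by $1$, and so do the remaining crossings, which have degree $0$. Two reds never cross.
\end{itemize}
This is Webster's KLR-like algebra in its faithful polynomial representation. The algebra $T$ is its quotient by the $1_\w$ with $\w$ beginning with a letter.

Products of crossings are drawn as diagrams. A diagram is \emph{reduced} if no two strands cross twice, and $c^*$ denotes the diagram $c$ read backwards.

\medskip
A \emph{shape} $z$ attaches to the $r$'th red, of colour $j$ say, a $j$-element subset $z_r$ of $\{1,2,3,4\}$. Thus shapes index the standard basis of a tensor product of exterior powers of $\mathbb C^4$. A \emph{$\w$-tableau} of shape $z$ assigns each letter of $\w$ to a red on its left, subject to the following condition for each red. Start with the set $\{1,\ldots,j\}$ and read the letters assigned to that red from left to right, each letter $c$ replacing $c$ by $c+1$. Then every replacement must be possible, with $c$ present and $c+1$ absent, and the result must be $z_r$.

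We call a shape $y$ \emph{short} if each red requires either one letter (it is \emph{active}) or none (it is \emph{idle}). Idle reds are written $\Ro_j$. Let $\w(y)$ be the word in which every active red $\R_j$ is directly followed by a letter $j$, and which has no other letters. We use these facts from \cite[Chapters 4 and 5]{We}.
\begin{description}
\item[(W1)] Choose any reduced diagram for each colour preserving matching of the letters of $\w$ and $\w'$. Multiplied by the monomials, all placed at the same end, these diagrams form a basis for $1_{\w'}\tilde T1_\w$.
\item[(W2)] $T$-mod is a highest weight category with standard modules $\Delta(z)$ and simple modules $L(z)$ indexed by shapes. The dimension of $1_\w\Delta(z)$ is the number of $\w$-tableaux of shape $z$. For $y$ short, $\Delta(y)$ is generated by the line $1_{\w(y)}\Delta(y)$.
\end{description}

We write $j^{(a)}$ for $a$ consecutive letters $j$ that have been declared to form a \emph{group}. For a word with groups, let $\partial_J$ be the product of the longest divided differences of the groups. Let $x^\rho$ be the product of their staircase monomials $x_1^{a-1}x_2^{a-2}\cdots x_{a-1}$, and let $c_0$ be the product of the factorials $a!$. Then $\partial_Jx^\rho\partial_J=\partial_J$. Since a nil-Hecke algebra is a matrix algebra over its centre, any finite dimensional module $M$ satisfies $\dim1_\w M=c_0\dim\partial_J1_\w M$.

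Let $y$ be short. A tableau $t$ of shape $y$ gives a matching from $\w(y)$ to $\w$. We call $t$ \emph{saturated} if any two strands ending in the same group cross. For such $t$ we choose a reduced diagram $c_t$ of the form $\partial_Jc'$, and we set
\[
\phi_t=c_t(1)\in\mathrm{Pol}_\w,\qquad I_t(F)=\text{the constant term of }c_t^*(x^\rho F).
\]

\begin{lemma}\label{gram}
Let $G=(I_s(\phi_t))$, where $s,t$ run over the saturated $\w$-tableaux of shape $y$. Then
\[
\dim1_\w L(y)=c_0\rank G.
\]
Moreover, $G_{st}=0$ unless $\deg c_s+\deg c_t+\deg x^\rho=0$.
\end{lemma}
\begin{dem}
Put $1_y=1_{\w(y)}$. By (W2), $1_yL(y)$ is a line, and the variables act on it as zero. If we move a letter of $\w(y)$ to the left of the red that it follows, we get a word with no tableaux of shape $y$. Hence a diagram passing through such a word kills $L(y)$.

A non-identity reduced diagram from $\w(y)$ to itself has a strand that ends directly after some red and starts to the left of that red. The diagram can therefore be drawn so as to end with a crossing $j\R_j\to\R_jj$. It then kills $L(y)$, and its image consists of polynomials without constant term. By (W1), every $u\in1_y\tilde T1_y$ thus acts on $1_yL(y)$ by the constant term $\chi(u)$ of $u(1)$.

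Since $L(y)$ is simple, $\dim\partial_J1_\w L(y)$ is the rank of the pairing $\chi(u\partial_Jv)$, for $u\in1_y\tilde T1_\w$ and $v\in1_\w\tilde T1_y$. A matching from $\w(y)$ to $\w$ that is not a tableau can be drawn so as to begin with a letter crossing its red to the left. So by (W1) we need only the diagrams $v$ that come from tableaux, without monomials. We draw these with the crossings inside the groups last. Then $\partial_Jv$ is zero or is some $c_t$ with $t$ saturated. The same applies to $u$. Since $\partial_J=\partial_Jx^\rho\partial_J$, the pairing has matrix $\chi(c_s^*x^\rho c_t)=I_s(\phi_t)$. The last statement holds because $\chi$ vanishes in non-zero degrees.
\end{dem}

A \emph{unit} is a word with groups and a short shape, having as many letters as active reds of each colour. The next Lemma describes how units interact.

\begin{lemma}\label{shuffle}
Let $\w$ be obtained from a concatenation of units $\w_1\cdots\w_N$ by moving letters to the right, keeping the order within each unit and keeping groups together. Suppose that no letter passes a letter or an active red of its own colour. Then:
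\begin{description}
\item[a)] The saturated tableaux for $\w$ are the tuples $t=(t_1,\ldots,t_N)$ of saturated tableaux for the units, and $\deg c_t-\sum_i\deg c_{t_i}$ is constant.
\item[b)] Up to a sign independent of $s$ and $t$,
\[
G_{st}=(I_{s_1}\otimes\cdots\otimes I_{s_N})(\Pi\,\phi_{t_1}\cdots\phi_{t_N}).
\]
Here $\Pi$ has a factor $x-x'$ for each two letters of adjacent colours that have passed each other, and a factor $x$ each time a letter passes an idle red of its own colour.
\end{description}
\end{lemma}
\begin{dem}
The letters of $\w_1$ can only be assigned to reds of $\w_1$, and they use up all its active reds. Continuing with $\w_2,\w_3,\ldots$ we get the description of the tableaux. Let $\sigma$ be the reduced diagram that moves the letters. Both $\sigma$ and $\sigma^*$ act as multiplication by polynomials that are symmetric in each group, and $\sigma^*\sigma=\pm\Pi$. We may therefore take $c_t=\sigma(c_{t_1}\otimes\cdots\otimes c_{t_N})$, and both parts follow.
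\end{dem}

A saturated tableau is called \emph{minimal} if $c_t$ has the least possible degree.

\section{The units $\U$ and $\Sp$}\label{units}
We now calculate the effect of two kinds of units. The first kind passes a symmetric polynomial on to the next unit. The second kind doubles the size of the Gram matrix.

\medskip
An \emph{ordinary unit} of colour $j$, with parameters $l$ and $k$, is a word $\U=\Hh\X$ with
\[
\Hh=\R_j^{\,l+k}\,j^{(l)},\qquad\X=j^{(k)}\quad\text{or}\quad\X=j\,\Ro_j^{\,d+1}\,j.
\]
The second form requires $k=2$, and in the first form we put $d=0$. The letters of $\Hh$ are called \emph{early} and those of $\X$ \emph{late}. Their sets of variables are $E$ and $X$. When applying Lemma \ref{shuffle}, we regard each idle red of $\X$ as a separate unit. In the second form the idle reds then contribute to $\Pi$ the factor $\omega=x_2^{d+1}$, where $x_2$ is the last variable. In the first form we put $\omega=1$.

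An ordinary unit has exactly one minimal tableau. Its diagram moves all the letters past the reds, producing a staircase monomial, and then applies the longest divided difference $\partial_{w_0}$. So $\phi=1$, and $I(F)$ is the constant term of $\partial_{w_0}(x^\rho F)$.

\begin{lemma}\label{ordinary}
Let $F$ be symmetric in $X$, and let $Y$ be a set of $k'$ further variables with $|k'-k|\le1$. Up to a sign independent of $F$,
\[
I\Big(\omega F\prod_{y\in Y,\,x\in E}(y-x)\Big)=\Theta(h_dF)(Y).
\]
Here $\Theta$ is linear, $\Theta s_\nu=0$ if $\nu_1>l$, and otherwise
\[
\Theta s_\nu=\begin{cases}s_\nu&\text{if }k'=k,\\ s_{(l,\nu_1,\ldots,\nu_k)}&\text{if }k'=k+1,\\ \delta_{\nu_1,l}\,s_{(\nu_2,\ldots,\nu_k)}&\text{if }k'=k-1.\end{cases}
\]
\end{lemma}
\begin{dem}
Since $\partial(x_2^{d+1}F)=-h_dF$, we may assume $\X=j^{(k)}$. On polynomials that are symmetric in $E$ and in $X$, the functional $I$ is, up to sign, integration over the Grassmannian of $k$-planes in $\mathbb C^{k+l}$. The dual Cauchy identity reads
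\[
\prod(y-x)=\sum_{\kappa\subseteq(l^{k'})}(-1)^{|\kappa|}s_{\kappa'}(E)\,s_{(l-\kappa_{k'},\ldots,l-\kappa_1)}(Y).
\]
In the cohomology ring, $(-1)^{|\kappa|}s_{\kappa'}(E)=s_\kappa(X)$. The class $s_\nu(X)$ vanishes if $\nu_1>l$. Otherwise it pairs non-trivially only with the class of the complement of $\nu$ in $(l^k)$, with a fixed sign.
\end{dem}

The \emph{special unit} is
\begin{equation}\label{S}
\Sp=\R_3^7\;3^{(4)}\;\R_2^2\;2\;3\;\Ro_3\,\R_3\;3\;2\;3^{(2)}.
\end{equation}
From left to right, we name its variables $E$ (four of them), $u$, $a$, $b_1$, $v$, $b_2$, $b_3$. Thus $u,v$ have colour $2$ and the others have colour $3$.

\begin{lemma}\label{special}
The unit $\Sp$ has exactly two minimal tableaux, $A$ and $B$. Let $f=h_1(b_2,b_3)h_2(b_2,b_3)$ and let $Y$ be a set of three further variables. Then, with rows and columns in the order $A,B$,
\[
\Big(I_s\big(f\phi_t\prod_{y\in Y,\,x\in E}(y-x)\big)\Big)_{s,t}=\pm\begin{pmatrix}s_{42}+s_{321}&s_{42}\\ s_{42}&s_{42}+s_{411}\end{pmatrix}(Y).
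\]
\end{lemma}
\begin{dem}
In a saturated tableau the last red receives the letter at $b_1$ (case $A$) or the letter at $b_2$ (case $B$). In either case the degree is least exactly when the other seven strands of colour $3$ all cross and the two strands of colour $2$ cross. Indeed, the remaining crossings contribute the same degree however these strands are permuted.

Both diagrams begin with the minimal diagrams for $\R_3^7$ and for $\R_2^2$. They continue by moving three letters $3$ past $\R_2^2$ and $u$. At this stage the polynomial is $1$, and the word ends in $u\;a\;b_1\;b_2\;v\;\Ro_3\R_3\;b_3$. Write $\partial_{ij}$ for the divided difference in $b_i,b_j$. The diagrams finish as follows.
\begin{itemize}
\item[$A$:] Move $b_2$ and $b_1$ past $v$. Move $v,b_1,b_2$ past the two reds. Apply $\partial_{23}$ and then $\partial_{12}$. Move $v$ past $b_1$.
\item[$B$:] Move $b_2$ past $v$. Move $b_1,v,b_2$ past the two reds. Apply $\partial_{23}$.
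\end{itemize}
Apart from the common red crossings, these steps have degrees $2-4+1$ and $1-2$, so both tableaux are minimal. Both diagrams have the form $\partial_Jc'$; for $A$ this uses the braid relation for $\partial_{12},\partial_{23}$. We get
\[
\phi_A=(b_1-v)\,\partial_{12}\partial_{23}(b_1^2b_2^2)=(b_1-v)\,e_2(b_1,b_2,b_3),\qquad\phi_B=\partial_{23}(b_1^2b_2^2)=b_1^2(b_2+b_3).
\]

We next run the diagrams backwards on a polynomial $g$ that is symmetric in $b_2,b_3$, including the factor $b_2$ of $x^\rho$. We also apply $\partial_{12}$, taken as the first factor of the longest divided difference for $\R_3^7$, and we put $b_3=0$. With $\theta=(b_1-v)(b_2-v)$, this gives
\[
J_A(g)=\theta\,\partial_{23}\partial_{12}(g)\big|_{b_3=0},\qquad J_B(g)=\partial_{12}\big((b_2-v)g\big)\big|_{b_3=0}.
\]
Both maps are linear over $v$ and over the symmetric polynomials in $b_1,b_2,b_3$. These specialize to symmetric polynomials in $b_1,b_2$, which is the meaning of $e_i,h_i$ below. We may therefore replace $\phi_A$, $\phi_B$ and $f$ by
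\[
e_2(b_1-v),\qquad e_2b_1,\qquad e_1h_2-(h_2+e_1^2)b_1+e_1b_1^2.
\]
The values on powers of $b_1$ are
\[
\begin{array}{c|cccc}g&1&b_1&b_1^2&b_1^3\\\hline J_A(g)&0&0&\theta&\theta e_1\\ J_B(g)&-1&-v&e_2-ve_1&e_1e_2-vh_2\end{array}
\]
and from these we obtain
\begin{equation}\label{Js}
\begin{gathered}
J_A(f\phi_A)=-e_2\theta(h_2+ve_1),\qquad J_B(f\phi_B)=-e_2^2(h_2-ve_1),\\
J_A(f\phi_B)=J_B(f\phi_A)=-e_2\theta h_2.
\end{gathered}
\end{equation}

The next part of the backward diagrams is the map
\[
\Psi(F)=\partial_{uv}\big((a-u)(b_1-u)(b_2-u)F\big)\big|_{u=v=0}.
\]
We have $\Psi(1)=-e_2-ae_1$, $\Psi(v)=-ae_2$ and $\Psi(v^j)=0$ for $j\ge2$. Hence $\Psi(\theta)=-e_2^2$ and $\Psi(\theta v)=-ae_2^2$. Using $h_3=e_1h_2-e_1e_2$, we find that $\Psi$ turns the three expressions in \eqref{Js} into
\[
s_{53}+a\,s_{43},\qquad s_{53}+a\,s_{52},\qquad s_{53},
\]
where the Schur polynomials are in $b_1,b_2$. The two divided differences that complete the symmetrization in $a,b_1,b_2$ send $a^js_{(\nu_1,\nu_2)}$ to $s_{(\nu_1-1,\nu_2-1,j)}$. This gives $s_{42}+s_{321}$, $s_{42}+s_{411}$ and $s_{42}$. What remains is the functional of an ordinary unit with $l=4$ and $k=3$, and so Lemma \ref{ordinary} finishes the proof.
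\end{dem}

\section{Sums of Kronecker products}\label{kronecker}
The purpose of this section is to assemble the units into a word with prescribed Gram matrix.

\medskip
Let $\U_i=\Hh_i\X_i$, for $1\le i\le m$, be ordinary units whose colours alternate between $1$ and $2$. Their \emph{chain} is the word
\begin{equation}\label{chain}
\Hh_1\,\Hh_2\,\X_1\,\Hh_3\,\X_2\cdots\Hh_m\,\X_{m-1}\,\X_m.
\end{equation}
Lemma \ref{shuffle} applies to it. Apart from the factors $\omega$, the polynomial $\Pi$ couples the late variables of $\U_i$ with the early variables of $\U_{i+1}$. So the entry of $G$ for the minimal tableau is computed, up to sign, by starting from $1$ and applying the maps of Lemma \ref{ordinary} for $\U_m,\ldots,\U_1$ in turn. The set $Y$ for $\U_{i+1}$ consists of the late variables of $\U_i$, and it is empty for $\U_1$. We call the intermediate polynomials the \emph{states}.

Suppose that $\U_i$ has colour $2$ and $\X_i=2^{(3)}$. To \emph{insert a special unit} at $i$, we replace $\X_i$ in \eqref{chain} by
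\begin{equation}\label{insert}
\R_3^7\,3^{(4)}\;\;\X_i\;\;\R_2^2\,2\,3\,\Ro_3\R_3\,3\,2\;\;\R_2^5\,2^{(3)}\;\;3^{(2)}\;\;\R_3^3\,3^{(2)}\;\;2\,\Ro_2^2\,2\;\;3.
\end{equation}
The new symbols form the unit $\Sp$ and the ordinary units $\U'=\R_2^5\,2^{(3)}\cdot2\,\Ro_2^2\,2$ and $\U''=\R_3^3\,3^{(2)}\cdot3$. We order all the units by their reds. The hypothesis of Lemma \ref{shuffle} still holds, and the new factors of $\Pi$ have the following effect.
\begin{itemize}
\item The early letters of $\U''$ are coupled with the late letters of $\U'$, and the early letters of $\U'$ are coupled with $b_2,b_3$. By Lemma \ref{ordinary}, $\U''$ produces $h_2$, and then $\U'$ produces the polynomial $f=h_1h_2$.
\item The set $E$ of $\Sp$ is coupled with $\X_i$. So the state entering $\U_i$ is multiplied by the matrix of Lemma \ref{special}.
\item The letters of $\X_{i+1}$, which have colour $1$, pass all seven letters of colour $2$ in $\Sp$ and $\U'$. The resulting factor is symmetric in the colour $2$ variables of each of these units, so those variables may be set to zero in it. It therefore multiplies the state entering $\U_{i+1}$ by $\prod_{x\in X_{i+1}}x^7$.
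\end{itemize}
After $N$ insertions there are $2^N$ minimal tableaux, and we regard the states as having coefficients in tensor powers of $\mathrm{Mat}_2(\Bbbk)$.

\medskip
Most of our states are homogeneous symmetric polynomials in two variables. Once its degree is known, such a polynomial is determined by its value at $(t,t^{-1})$. The value of $s_\nu$ is
\[
[m]=\frac{t^m-t^{-m}}{t-t^{-1}},\qquad m=\nu_1-\nu_2+1,
\]
and we call $m$ its \emph{position}.

\begin{lemma}\label{operations}
Each of the following operations on such states is realized, up to sign, by at most three units of the chain and at most one insertion. The number of symbols used is linear in the degree of the state.
\begin{description}
\item[a)] Multiplication by $t+t^{-1}$.
\item[b)] Deletion of all positions above a given bound.
\item[c)] Tensoring with $(t^4+t^{-4})Z_2+(t^2+t^{-2})Z_1+Z_0$, for a fixed basis $Z_0,Z_1,Z_2$ of the symmetric $2\times2$ matrices over $\mathbb F_p$.
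\end{description}
\end{lemma}
\begin{dem}
Take $k=k'=2$ in Lemma \ref{ordinary}. With $l$ large and $d=1$ we get {\bf a)}. With $d=0$ and a suitable $l$ we get {\bf b)}. With $d=0$ and $l$ large we get the identity, which we use to adjust the alternation of colours.

For {\bf c)}, let $L$ be the degree of the state plus $20$. Let $\U_{i+1}$ have colour $1$ with $(l,k)=(L,2)$, let $\U_i$ have colour $2$ with $(l,k)=(L+2,3)$, and insert a special unit at $i$. The factor $(x_1x_2)^7$ has value $1$ at $(t,t^{-1})$. After this factor, $s_\nu$ is sent to $s_{(L,\nu)}$ and multiplied by an entry $g$ of the matrix in Lemma \ref{special}. Then the terms with first row $L+2$ are kept, and this row is removed.

Since $L$ is large, the bialternant formula shows that the net effect is multiplication by the coefficient of $x^2$ in $g(x,x_1,x_2)$. By the branching rule, this coefficient is
\[
s_4+s_{31}+s_{22}\ \text{ for }s_{42},\qquad s_{31}\ \text{ for }s_{411},\qquad s_{31}+s_{22}\ \text{ for }s_{321}.
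\]
The polynomials $s_4,s_{31},s_{22}$ have values $[5],[3],[1]$. So {\bf c)} holds with
\[
Z_2=\begin{pmatrix}1&1\\1&1\end{pmatrix},\qquad Z_1=2Z_2+\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad Z_0=3Z_2+\begin{pmatrix}2&0\\0&1\end{pmatrix},
\]
and these matrices form a basis.
\end{dem}

The characteristic enters in the next Lemma.

\begin{lemma}\label{delete}
Let $q$ be a power of $p$, and consider states supported on positions $m$ with $|m-3q|<q/2$. Deletion of any single position $c$ in this range is a composition of $O(q)$ operations of types {\bf a)} and {\bf b)}.
\end{lemma}
\begin{dem}
For any power $q'$ of $p$ we have $(t+t^{-1})^{q'}=t^{q'}+t^{-q'}$. Multiplication by this sends $[m]$ to $[m+q']+[m-q']$. If $0<m<q'$ and we then delete the positions $\ge q'$, the result is $-[q'-m]$. Take $q'=p^2q$. Conjugating {\bf b)} by this reflection, we can delete all positions \emph{below} a given bound, for states supported below $6q$.

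Now multiply by $t^q+t^{-q}$ and delete all positions outside the open interval $(c-q,c+q)$. For $m$ in this interval, this sends $[m]$ to $[m+q]$ if $m<c$, to $[m-q]$ if $m>c$, and to $0$ if $m=c$. Doing it twice kills $[c]$ and fixes all the other $[m]$.
\end{dem}

\begin{proposition}\label{universal}
Let $M_{r,j}$, for $1\le r\le R$ and $1\le j\le N$, be symmetric $2\times2$ matrices over $\mathbb F_p$, and put $M=\sum_rM_{r,1}\otimes\cdots\otimes M_{r,N}$. One can construct, in time polynomial in $R$ and $N$, a word $\w$ with groups and a short shape $y$ such that
\[
\dim1_\w L(y)=c_0\rank M.
\]
\end{proposition}
\begin{dem}
Suppose that we apply {\bf a)} repeatedly, deleting chosen positions after each application. Then every coefficient of the state is sent along all the lattice paths, with steps $\pm1$, that avoid the deleted points. Coefficients at distance at least $4$ do not interfere in one step. So we can perform the following actions, in parallel on coefficients that are far enough apart.
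\begin{itemize}
\item Move a coefficient, by keeping only one of its two successors.
\item Copy it, by keeping both successors and moving them apart.
\item Add two neighbouring coefficients, by leading them to the same position.
\item Multiply it by $a\in\{1,\ldots,p-1\}$, since there are exactly $a$ paths with $a$ steps from $m$ to $m+a-2$. To multiply by $0$ we delete it.
\end{itemize}

Let $K$ be a sufficiently large constant, depending only on $p$. Let $q$ be the least power of $p$ above $4K(R+1)$ and put $m_r=3q+2Kr$. All the actions below take place in the range of Lemma \ref{delete}. We begin with a unit that produces $h_{3q-1}$, that is $[3q]$. By copying and moving we reach the state $\sum_r[m_r]$.

Suppose that we have reached the state $\sum_rM_{r,1}\otimes\cdots\otimes M_{r,j-1}\,[m_r]$. Apply {\bf c)} and keep only the positions $m_r-4$, $m_r$ and $m_r+2$. They carry the new tensor factors $Z_2$, $Z_0$ and $Z_1$. In one step we move them to $m_r-5$, $m_r-1$ and $m_r+3$. We then spread them further apart, multiply them by the coordinates of $M_{r,j}$ in the basis $Z_2,Z_0,Z_1$, add them, and return to $m_r$. This takes a bounded number of steps and stays within distance $K$ of $m_r$. We have now reached the corresponding state for $j$.

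After $N$ rounds we add up all the coefficients and obtain $M\cdot s_\nu$ for a single known $\nu$. Two last units, with $(l,k)=(\nu_1,2)$ and $(l,k)=(\nu_2,1)$, turn this into $\pm M$. The number of units and the degrees of the states are polynomial, and so is the length of the resulting word $\w$.

Thus the submatrix of $G$ indexed by the minimal tableaux is $\pm M$. Every operation was homogeneous and the final degree is zero. Hence $\deg c_s+\deg c_t+\deg x^\rho$ is zero when $s$ and $t$ are minimal, and it is positive otherwise. By Lemma \ref{gram} all the other entries of $G$ vanish, and the Proposition follows.
\end{dem}

\section{From $T$ to $\Bbbk\Si_n$}\label{passage}
We now show that the number $\dim1_\w L(y)$ can be read off from a formal character of a symmetric group.

\medskip
We use the minuscule case of Losev and Webster's uniqueness Theorem \cite[Theorem 6.1]{LW}. Order the shapes by $z\le z'$ if, for every $r$, the weight of $(z_1,\ldots,z_r)$ minus that of $(z'_1,\ldots,z'_r)$ is a sum of positive roots, and the total weights agree.
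\begin{description}
\item[(LW)] Let $\mathcal C$ be a highest weight category over $\Bbbk$ for this poset, with a categorical $\mathfrak{sl}_4$-action. Suppose that $F_c$ and $E_c$ send the standard object for $z$ to an object with a standard filtration. Suppose that its factors are obtained, once each, by replacing $c$ by $c+1$, respectively $c+1$ by $c$, in one of the sets $z_r$. Then $\mathcal C\simeq T$-mod, with matching standard objects.
\end{description}

Consider an abacus with positions $pr+s\ge0$, where $r$ is the \emph{level} and $s\in\{0,\ldots,p-1\}$ is the \emph{class}. A set of $\beta$ beads defines the partition whose parts count the holes below each bead. Moving a bead from $b$ to a hole at $b-1$ removes a node of residue $b-\beta$.

Let $\w$ be a word of length $W$ that has a tableau of shape $y$. Give its symbols the levels $W-1,\ldots,1,0$, from left to right. For a shape $z$, define the partition $\lambda(z)$ as follows.
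\begin{itemize}
\item On the level of a letter there is a single hole, in class $0$.
\item On the level of the $r$'th red the holes are in the classes $\{0\}\cup z_r$.
\item On the levels $\ge W$ there are no beads.
\end{itemize}
This is where we need $p\ge5$. Let $\Xi$ be the set of shapes with the same total weight as $y$. The $\lambda(z)$ with $z\in\Xi$ are partitions of the same number $n$, which is polynomial in $W$. They are $p$-regular because class $0$ has no beads.

\begin{lemma}\label{subquotient}
Let $z,z'\in\Xi$.
\begin{description}
\item[a)] We have $d_{\lambda(z)\lambda(z')}=[\Delta(z):L(z')]$.
\item[b)] Suppose that $d_{\lambda(z)\mu}\ne0$ and $\mu\notin\lambda(\Xi)$. Then $\mu$ has a display with as many beads in each class as $\lambda(z)$. On the lowest level where the numbers of holes differ, $\mu$ has fewer holes.
\end{description}
\end{lemma}
\begin{dem}
Choose $W'\ge W$ such that $\lambda(y)$ has $m\ge n$ holes on the levels below $W'$. For a partition $\mu$ of $n$ with at most $\beta$ parts, let $h(\mu)=(h_1>\cdots>h_m)$ list its $m$ lowest holes. The $j$'th lowest hole is at $\beta-\mu'_j+j-1$. So $h(\mu)$ is the $\rho$-shift of the weight $-w_0\mu'$ of $GL_m$, up to a power of the determinant. We label Weyl modules and simple modules for $GL_m$ by $\rho$-shifted weights. By the Schur functor \cite[Chapter 6]{Gr} and duality, $d_{\lambda\mu}$ is the multiplicity of the simple module for $h(\mu)$ in the Weyl module for $h(\lambda)$.

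Let $\pi(h)=(\lfloor h_a/p\rfloor)_a$ and $\pi_0=\pi(h(\lambda(y)))$. By the strong linkage principle \cite[II.6.13]{Ja}, the composition factors of a Weyl module are reached by steps
\[
(h_a,h_b)\mapsto(h_b+kp,\;h_a-kp),\qquad a<b,\quad h_b+kp<h_a.
\]
Such a step preserves the multiset of classes, and it subtracts a non-negative multiple of a positive root from $\pi(h)$. If it fixes $\pi(h)$, then it exchanges the classes of the two entries and gives the smaller class to the $a$'th entry.

Suppose that $h(\mu)$ has the same multiset of classes as $h(\lambda(y))$ and that $\pi(h(\mu))=\pi_0$. Counting holes in the classes $0,5,\ldots,p-1$ shows that $\mu\in\lambda(\Xi)$. So in {\bf b)} we have $\pi(h(\mu))<\pi_0$ in the dominance order. Looking at the last coordinate where the two differ, we obtain {\bf b)}.

For {\bf a)}, take the Serre subcategory of $GL_m$-modules generated by the simple modules with $\pi(h)\le\pi_0$, and form its quotient by those with $\pi(h)<\pi_0$. By strong linkage this is a highest weight category. Let $\mathcal C$ be the sum of its blocks whose weights are the $h(\lambda(z))$, for all shapes $z$. The description of the steps that fix $\pi$ shows that $\mathcal C$ is a highest weight category for the above order on shapes.

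The translation functors give a categorical action on $GL_m$-modules \cite[\S7.5]{CR}, \cite{Ro}. On Weyl modules, $F_c$ moves one entry of $h$ from class $c$ to class $c+1$ in all possible ways, and $E_c$ does the reverse. For $c=1,2,3$ these moves preserve $\pi$, so the action descends to $\mathcal C$. Now (LW) gives {\bf a)}.
\end{dem}

\begin{proposition}\label{transfer}
From $\w$ and $y$ one can compute in polynomial time a residue sequence $\ii$ and a positive integer $c_1$ such that
\[
\dim e(\ii)D^{\lambda(y)}=c_1\dim1_\w L(y).
\]
\end{proposition}
\begin{dem}
We describe $\ii$ backwards, as a list of instructions for removing nodes. A \emph{sweep} of type $(b_1,\ldots,b_{p-1})$ consists of the steps $s=1,\ldots,p-1$, in this order. Step $s$ moves $b_s$ beads down by one place, from class $s$ to class $s-1$. After the sweep we shift all beads up by one and add a bead at $0$, which does not change the partition. A sweep thus prescribes a sequence of residues. The moves within one step are independent, so each way of performing the sweep accounts for $\prod_sb_s!$ orders of removal.

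Suppose that class $0$ has no beads above the lowest hole, and let $b_s$ be the number of beads of class $s$ above that hole. The following two facts are immediate.
\begin{itemize}
\item The \emph{full} sweep, of type $(b_s)$, can be performed in exactly one way, since every available bead must move. Its net effect is to fill the lowest hole.
\item Replace $b_c$ by $b_c-1$, for some $c\in\{1,2,3\}$. Then one bead of class $c$ stays behind. Step $c+1$ is possible only if this bead has a hole directly above it. The net effect is to fill the lowest hole and to move one hole from class $c+1$ to class $c$, in any possible way.
\end{itemize}

We treat the levels from the bottom up, that is, we read $\w$ from right to left. Let $b_s$ be the number of beads of class $s$ on the current and higher levels, not counting filled holes. For a letter $c$ we prescribe one sweep with $b_c$ replaced by $b_c-1$. For a red of colour $j$ we prescribe $j+1$ sweeps of type $(b_s)$.

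Apply these instructions to some $\lambda(z)$ with $z\in\Xi$, or to some $\mu$ as in Lemma \ref{subquotient} {\bf b)}. Suppose that, on reaching a red of colour $j$, its level has holes exactly in the classes $0,\ldots,j$. Then the sweeps are full and they fill these holes. Suppose instead that the level has a bead in one of these classes, and let $s$ be the least such class. Once the holes in the classes $0,\ldots,s-1$ have been filled, this bead cannot move. Then step $s$ of the next sweep is impossible.

As long as every level reached has at most the expected number of holes, these are the only two cases. In particular the numbers $b_s$ do not depend on the partition or on the choices made. So the instructions define one sequence $\ii$, and one product $c_1$ of factorials.

For $\lambda(z)$, a way of carrying out the instructions is a choice of a red to the left of each letter, such that undoing the letters returns each set $z_r$ to its initial value. This is exactly a $\w$-tableau of shape $z$. By (W2),
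\[
\dim e(\ii)S^{\lambda(z)}=c_1\dim1_\w\Delta(z)\qquad\text{for all }z\in\Xi.
\]
For $\mu$ as in Lemma \ref{subquotient} {\bf b)}, the instructions fail at the latest on the first level with too few holes. So $e(\ii)S^\mu=0$, and hence $e(\ii)D^\mu=0$.

By Lemma \ref{subquotient} {\bf a)}, the families $\dim e(\ii)D^{\lambda(z)}$ and $c_1\dim1_\w L(z)$, for $z\in\Xi$, now solve the same unitriangular system of equations. They are therefore equal.
\end{dem}

\section{The complexity of $\Char$ and $\Dec$}\label{final}
Propositions \ref{universal} and \ref{transfer} together establish \eqref{key}, with $c=c_0c_1$. In this last section we derive our main result from it.

\begin{theorem}\label{main}
Let $p\ge5$ be a fixed prime.
\begin{description}
\item[a)] The functions $\Char$ and $\Dec$ are computable in polynomial space.
\item[b)] Every language in $\PS$ can be decided in polynomial time from two values of $\Char$. Thus $\Char$ is $\PS$-complete, and it is computable in polynomial time if and only if $\mathrm P=\PS$.
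\item[c)] We have $\PS=\CP^{\Dec}$. If $\Dec\in\mathrm{GapP}$, in particular if $\Dec$ is in $\#\mathrm P$ or is computable in polynomial time, then $\PS=\CP=\mathrm{PP}$. If $\Dec$ is computable within the counting hierarchy, then $\PS=\mathrm{CH}$.
\item[d)] The last two assertions of {\bf c)} also hold with $\Dec$ replaced by the weight multiplicities of the simple polynomial $GL_n(\Bbbk)$-modules of degree $n$.
\end{description}
\end{theorem}

The proof requires one more Lemma. It is a variant of the standard encoding of space bounded computations by exponentially large matrices, compare \cite{FL}.

\begin{lemma}\label{machine}
Let $\mathcal L\in\PS$. From an input $\xi$ one can compute in polynomial time two matrices $M_0,M_1$, presented as sums of Kronecker products of symmetric $2\times2$ matrices over $\mathbb F_p$, such that
\[
\xi\notin\mathcal L\iff\rank M_1=\rank M_0+1.
\]
\end{lemma}
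\begin{dem}
Take a deterministic one-tape Turing machine for $\mathcal L$ that halts on every input, uses polynomially many cells, and has a unique accepting configuration $a$. Let $s$ be its initial configuration on $\xi$. Encode each cell by a block of bits, recording its symbol, and also the state if the head is there. The moves of the machine are given by polynomially many \emph{rules}. Each rule prescribes the bits of two adjacent cells and flips some of these bits. Add one extra \emph{flag} bit for each rule.

We define a graph on the set of all bit strings. Consider a rule and a string that has all flags $0$ and satisfies the prescription of the rule. Starting from this string, draw the path that switches on the flag of the rule, flips the required bits one at a time in a fixed order, and switches the flag off. Different paths have no interior vertex in common.

The edges fall into polynomially many families, one for each rule and each step along its paths. Within a family, every coordinate is free, or has a fixed value, or is the one being flipped. So the Laplacian $\Lambda$ of the graph is a sum of polynomially many Kronecker products, with factors among
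\[
\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad\begin{pmatrix}0&0\\0&1\end{pmatrix},\quad\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\]
The diagonal matrix units $E_{aa}$ and $E_{ss}$ are also such products. Put $M_0=\Lambda+E_{aa}$ and $M_1=M_0+E_{ss}$.

The components of $a$ and $s$ are subdivisions of components of the configuration graph of the machine. In each of the latter, every configuration has at most one successor and some configuration has none. So they are trees, and they coincide if and only if $\xi\in\mathcal L$. By the matrix-tree theorem, the Laplacian of a tree has corank one over any field, and it becomes invertible when $1$ is added to a diagonal entry.

If $\xi\notin\mathcal L$, adding $E_{ss}$ therefore raises the rank by one. If $\xi\in\mathcal L$, then $M_0$ is already invertible on the component of $s$, and the rank cannot rise.
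\end{dem}

\begin{dem}
(Theorem \ref{main}). For {\bf a)}, choose a power $q$ of $p$ with $n!\le q\le p\cdot n!$. Then
\[
e(\ii)=\prod_{a=1}^n\big(1-(L_a-i_a)^{p-1}\big)^q.
\]
The number $\Char(\lambda,\ii)$ is the rank of the matrix $\langle e_s,e(\ii)e_t\rangle$, where $e_s,e_t$ run over the standard polytabloids in the permutation module for $\lambda$. The matrices of the $L_a$ and of the polytabloids have size at most $n!$, and their entries are computable in polynomial space.

Iterated matrix products and ranks over $\mathbb F_p$, as well as solutions of linear systems over $\mathbb Q$, are computable in space polylogarithmic in the size of the matrices \cite{BGH,Mu}. This proves {\bf a)} for $\Char$. It follows for $\Dec$, since the $d_{\lambda\mu}$ are the unique solution of
\begin{equation}\label{system}
\dim e(\ii)S^\lambda=\sum_\mu d_{\lambda\mu}\Char(\mu,\ii),\qquad\ii\in\mathbb F_p^n.
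\end{equation}

For {\bf b)}, apply \eqref{key} to the two matrices of Lemma \ref{machine}. We obtain, in polynomial time, data $(\lambda_0,\ii_0,c)$ and $(\lambda_1,\ii_1,c')$ such that
\begin{equation}\label{test}
\xi\notin\mathcal L\iff c\,\Char(\lambda_1,\ii_1)-c'\,\Char(\lambda_0,\ii_0)-cc'=0.
\end{equation}
Together with {\bf a)}, this proves {\bf b)}.

For {\bf c)}, we invert \eqref{system} for $p$-regular $\lambda$ and get
\[
\Char(\lambda,\ii)=\sum_{k\ge0}(-1)^k\sum_{\lambda=\mu_0\lhd\mu_1\lhd\cdots\lhd\mu_k}d_{\mu_0\mu_1}\cdots d_{\mu_{k-1}\mu_k}\,\dim e(\ii)S^{\mu_k},
\]
where all the $\mu_j$ are $p$-regular. The chains have length at most $n^2$, because $\sum_a(a-1)\mu_a$ decreases strictly along them. The last factor counts tableaux and so lies in $\#\mathrm P$. By the closure properties in section \ref{notation}, $\Char$ lies in $\mathrm{GapP}^{\Dec}$, and it lies in $\mathrm{GapP}$ if $\Dec$ does. Since $\PS$ is closed under complement, \eqref{test} gives $\PS\subseteq\CP^{\Dec}$, respectively $\PS\subseteq\CP$. The reverse inclusion $\CP^{\Dec}\subseteq\PS$ follows from {\bf a)}. The assertion about $\mathrm{CH}$ is then immediate.

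Finally, for {\bf d)}, let $V$ be the simple $GL_n$-module with highest weight $\lambda'$. The coefficient of $s_\nu$ in its character is $\sum_{w\in\Si_n}\mathrm{sgn}(w)\dim V_{\nu+\rho-w\rho}$. Applying the Schur functor and twisting by the sign representation, we get
\[
\Char(\lambda,\ii)=\sum_{\nu}\sum_{w\in\Si_n}\mathrm{sgn}(w)\,\dim V_{\nu+\rho-w\rho}\,\dim e(\ii)S^{\nu'}.
\]
We now argue as for {\bf c)}.
\end{dem}

\begin{remark}\normalfont
Two questions are left open. First, our construction uses five classes on the abacus, and so it says nothing about $p=2$ and $p=3$. Second, the reduction to $\Dec$ in {\bf c)} involves an exponential sum. We have not proved that $\Dec$ itself is $\PS$-hard under polynomial time reductions, as $\Char$ is.
\end{remark}

\end{document}
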